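\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\tp}{\tilde\phi}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Time-changes of higher step nilflows]{Polynomial decay of correlations\\ for time-changes of higher step nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every nilflow on a compact nilmanifold of any step, the correlations of all orders of every non-trivial smooth time-change decay polynomially. The main estimate says that ergodic integrals of length $T$ exceed $T^{1/2-\varepsilon}$ outside a set of polynomially small measure. It also applies to Weyl sums of degree at least three with any Diophantine leading coefficient. The proof rescales the nilmanifold, and replaces the missing moduli space by a height function which contracts on average. We also construct a Diophantine nilflow with no weakly mixing smooth time-change.
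\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

In this paper we prove power law bounds on the correlations of smooth time-changes of nilflows, on nilmanifolds of arbitrary step. A nilflow has a toral factor and is never weakly mixing, but a change of speed along the orbits can destroy this factor. A.~Avila, G.~Forni, D.~Ravotti and C.~Ulcigrai \cite{AFRU}, extending \cite{AFU,Ra}, showed that within a dense class the time-changes of a uniquely ergodic non-toral nilflow are either measurably trivial or mixing. Their proof gives no rate, and they ask for one \cite[Problem 3]{AFRU}. The expectation that the rate is polynomial was formulated by Forni and A.~Kanigowski \cite{FK1}. We confirm it for almost every nilflow on every nilmanifold.

Let $G$ be a connected, simply connected nilpotent Lie group with Lie algebra $\g$, let $\Gamma$ be a lattice, and let $\mu$ be the invariant probability measure on $M=\Gamma\backslash G$. For $X\in\g$ we write
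\[
\phi_t(x)=x\exp(tX),\qquad I_Tf=\int_0^Tf\circ\phi_t\,dt .
\]
We call $X$ \emph{Diophantine} if there are $c,C>0$ such that $|l(X)|\ge c|l|^{-C}$ for all non-zero linear forms $l$ on $\g/[\g,\g]$ with integer values on $\log\Gamma$. A \emph{coboundary} is a function $Xu$ with $u\in C^\infty(M)$, and two functions are \emph{cohomologous} if they differ by a coboundary. A smooth function $\tau>0$, always normalised by $\int\tau\,d\mu=1$, defines a \emph{time-change}: the flow $\tp_t$ of $\tilde X=X/\tau$. It preserves $\mu_\tau=\tau\mu$. The time-change is \emph{trivial} if $\tau-1$ is a coboundary, and it is then smoothly conjugate to the nilflow.

\begin{theorem}\label{thm:mix}
For Lebesgue almost every $X\in\g$ the following holds. For every non-trivial smooth time-change and every $m\ge2$ there are $C,\delta>0$ such that, for all Lipschitz functions $F_1,\dots,F_m$ and all $t_1<\dots<t_m$,
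\begin{equation}\label{eq:mix}
\Big|\int\prod_{i=1}^mF_i\circ\tp_{t_i}\,d\mu_\tau-\prod_{i=1}^m\int F_i\,d\mu_\tau\Big|\le C\Delta^{-\delta}\prod_{i=1}^m\|F_i\|_{\rm Lip},
\end{equation}
where $\Delta=\min_i(t_{i+1}-t_i)$.
\end{theorem}

This should be compared with the results of Forni and Kanigowski for three-dimensional Heisenberg nilmanifolds. For generic time-changes and $m=2$ they obtain a polynomial rate when the frequency is of bounded type, and the rate $t^{-1/(1+\log^at)}$, $a>1/2$, for almost every frequency \cite{FK1}. For bounded type they also prove multiple mixing \cite{FK2}. We know of no published rate in higher step. The obstacle, pointed out in \cite{AFRU}, is the lack of pointwise lower bounds for ergodic integrals on sets of large measure. Our main estimate provides such bounds.

\begin{theorem}\label{thm:lower}
For Lebesgue almost every $X\in\g$ the following holds. For every $f\in C^\infty(M)$ of zero average which is not a coboundary, and every $\varepsilon>0$, there are $C,\delta>0$ such that
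\begin{equation}\label{eq:lower}
\mu\big\{|I_Tf|\le T^{1/2-\varepsilon}\big\}\le CT^{-\delta}\qquad\text{for all }T\ge1 .
\end{equation}
\end{theorem}

The exponent $1/2$ is optimal, since $\|I_Tf\|_2=O(T^{1/2})$. On the quasi-Abelian nilmanifolds of L.~Flaminio and Forni \cite{FF14}, the Diophantine condition alone suffices beyond the second step.

\begin{theorem}\label{thm:QA}
Suppose that $\g$ has an Abelian ideal of codimension one, and let $X$ be any Diophantine element. Then \eqref{eq:mix} and \eqref{eq:lower} hold for all $\tau$ and $f$ as above which are not cohomologous to a function on the maximal $2$-step quotient of $M$.
\end{theorem}

Write $e(t)=\exp(2\pi\imath t)$.

\begin{corollary}\label{cor:Weyl}
Let $k\ge3$, let $a_k$ be a Diophantine number of any exponent, and let $\varepsilon>0$. There are $C,\delta>0$ such that, for all $N\ge1$,
\[
\operatorname{Leb}\Big\{(a_1,\dots,a_{k-1})\in[0,1]^{k-1}:\Big|\sum_{n=0}^{N-1}e(a_kn^k+\dots+a_1n)\Big|\le N^{1/2-\varepsilon}\Big\}\le CN^{-\delta}.
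\]
\end{corollary}

The classical fourth moment argument gives such a lower bound only on a set of positive measure.

On a general nilmanifold, ``almost every'' cannot be replaced by ``every Diophantine'' in Theorem \ref{thm:mix}.

\begin{theorem}\label{thm:example}
There is a Diophantine nilflow on a five-dimensional Heisenberg nilmanifold with the following property. For every smooth $f$ of zero average there is a measurable $u$ such that, for each $t$, $I_tf=u\circ\phi_t-u$ almost everywhere. This nilflow has non-trivial smooth time-changes, but none of them is weakly mixing.
\end{theorem}

We do not compute the exponents $\delta$, which depend on $\tau$ or $f$. The full measure set in Theorems \ref{thm:mix} and \ref{thm:lower} is not explicit, and we do not prove in general that it depends only on the toral frequencies.

\medskip
Our starting point is the rescaling method of \cite{FF14}. There, a basis of $\g$ is deformed by maps which are not automorphisms. The size of an ergodic integral is read off from the scaling of invariant distributions, provided that the deformed geometry does not degenerate at the given point. Since there is no recurrent dynamics on a moduli space, degeneration is controlled at all intermediate scales by estimates in the mean and a Borel--Cantelli argument. This yields upper bounds, for which a loss $T^\varepsilon$ at each scale is acceptable.

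For lower bounds we need \emph{bounded} geometry at most scales, outside a set of polynomially small measure. We rescale a Heisenberg triple $(X,Y,Z)$ in $\g$ to $(nX,Y/n,Z)$. In place of the average width of \cite{FF14} we use a \emph{height}, which measures how far the local mass of a theta function is from its mean. The new point is that the height contracts on average under the shears $X\mapsto X+\beta Y$. It thus behaves like the height of a unimodular lattice in the work of Eskin, Margulis and Mozes \cite{EMM}, although no lattice is present. The role of unimodularity is played by a classical identity of radar theory, due to Siebert and Sussman \cite{Su}: the squared modulus of an ambiguity function is its own Fourier transform.

Several other ingredients have known models. Theta functions describe ergodic integrals in the Heisenberg case \cite{FF06,CM}. Our separation of low and high frequencies resembles that of \cite{GMW}. Large deviations are derived from contraction inequalities in \cite{At}, and our counting of holes is a mean porosity argument as in \cite{KoR}. The comparison of the two ends of an orbit segment comes from \cite{AFU}. The passage from shearing to mixing follows \cite{Ma,FU,FK1}, with \cite{BEG,KR} for higher orders and \cite{Ra,AFRU} for central extensions. Theorem \ref{thm:example} adapts Khintchine's construction of singular vectors \cite{Kh}.

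Section \ref{sec:rep} collects the representation theory. Section \ref{sec:contr} proves the contraction inequality, and section \ref{sec:height} deduces that most scales are good. The lower bounds are proved in section \ref{sec:lower} and the bounds on correlations in section \ref{sec:mix}. Section \ref{sec:example} contains the example.

\section{Heisenberg triples and invariant distributions}\label{sec:rep}

In this section we describe the Schr\"odinger model, the obstructions to the cohomological equation, and the rescaling. We refer to \cite{AGH} for nilflows and to \cite[Chapter 1]{Fo} for the Heisenberg group. We write $A\lesssim B$ for $A\le CB$. Constants may depend on $M$, on the vector fields and on the fixed function under study, but never on points or scales.

\subsection{Heisenberg triples}
Let $\g=\g_1\supset\dots\supset\g_k\ne0$ be the lower central series, and let $G_i=\exp\g_i$ and $M_i=M/G_{i+1}$. On a torus, every smooth function of zero average is a coboundary for Diophantine $X$, so we assume $k\ge2$. Then $M$ is a principal torus bundle over $M'=M_{k-1}$, and $L^2(M)=\bigoplus_\lambda L^2_\lambda$. Here $\lambda$ runs through a lattice in $\g_k^*$, and $\exp W$ acts on $L^2_\lambda$ by $e(\lambda(W))$ for $W\in\g_k$. We write $f=\sum f_\lambda$ and $f_*=f-f_0$. Right translation by $\exp W$, $W\in\g$, has norm polynomial in $|W|$ on $C^r(M)$ and on the Sobolev space $H^r(M)$.

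\begin{lemma}\label{lem:Y}
If $X$ is Diophantine, then for almost every $Y\in\g_{k-1}$ there are $c,C>0$ such that the central element $Z=[X,Y]$ satisfies
\begin{equation}\label{eq:Z}
|\lambda(Z)|\ge c|\lambda|^{-C}\qquad\text{for all }\lambda\neq0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $(Y_a)$ be a basis of $\g_{k-1}$ in $\log\Gamma$. The forms $W\mapsto\lambda([W,Y_a])$ vanish on $\g_2$, are integral on $\log\Gamma$, and have norm $O(|\lambda|)$. They are not all zero, as $[\g,\g_{k-1}]=\g_k$. Hence $Y\mapsto\lambda([X,Y])$ has norm at least $c|\lambda|^{-C}$, and the Borel--Cantelli lemma applies.
\end{proof}

Assume \eqref{eq:Z}. For $u=(t,\gamma)\in\R^2$ put $x\cdot u=x\exp(tX+\gamma Y)$ and $\pi(u)f(x)=f(x\cdot u)$. On $M'$ this is an action of $\R^2$. Let $\lambda\ne0$ and $\hbar=\lambda(Z)$. By the Stone--von Neumann theorem, $L^2_\lambda\cong L^2(\R,ds)\otimes K_\lambda$ for a Hilbert space $K_\lambda$, with
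\[
X=-\frac d{ds},\qquad Y=-2\pi\imath\hbar s,\qquad \pi(t,\gamma)\psi(s)=e\big(-\hbar\gamma(s-t/2)\big)\psi(s-t).
\]
If $f$ is smooth, the $f_\lambda$ are $K_\lambda$-valued Schwartz functions. By \eqref{eq:Z}, their seminorms decay faster than any power of $|\lambda|$. Integration along the flow is convolution in $s$, and $\|f_\lambda\|_{L^1(\R,K_\lambda)}\lesssim\|f_\lambda\|_2+|\hbar|^{-1}\|Yf_\lambda\|_2$. Hence, for some $r$,
\begin{equation}\label{eq:L2}
\Big\|\int w(t)\,f_*\circ\phi_t\,dt\Big\|_2\lesssim\|w\|_{L^2(\R)}\|f\|_{C^r}.
\end{equation}

\subsection{The cohomological equation}
The map $\cD_\lambda f=\int f_\lambda(s)\,ds\in K_\lambda$ is a vector-valued $X$-invariant distribution, and
\begin{equation}\label{eq:var}
\lim_{T\to\infty}T^{-1}\|I_Tf_*\|_2^2=\sum_{\lambda\ne0}\|\cD_\lambda f\|^2 .
\end{equation}
We call $f\in C^\infty(M)$ \emph{non-degenerate} if $f_*$ is not a coboundary. The next lemma is a form of the results of \cite{FF07}; we include a proof.

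\begin{lemma}\label{lem:CE}
Under \eqref{eq:Z}, $f$ is non-degenerate if and only if $\cD_\lambda f\ne0$ for some $\lambda\neq0$. In that case $Zf$ is non-degenerate too.
\end{lemma}
\begin{proof}
Each $\cD_\lambda$ vanishes on coboundaries, and $\cD_\lambda Zf=2\pi\imath\hbar\cD_\lambda f$. Suppose that all $\cD_\lambda f$ vanish. Let $\chi(s)$ be smooth, equal to $1$ for $s\le-1$ and to $0$ for $s\ge1$. The solution $u_\lambda(s)=-\int_{-\infty}^sf_\lambda=\int_s^\infty f_\lambda$ of $Xu_\lambda=f_\lambda$ equals
\[
-\int_0^\infty\pi(t,0)\big(\chi(\cdot+t)f_\lambda\big)\,dt+\int_{-\infty}^0\pi(t,0)\big((1-\chi)(\cdot+t)f_\lambda\big)\,dt .
\]
For $W\in\g$ the bracket $[W,Y]$ lies in $\g_k$. Thus $[W,a(s)]=-\hbar^{-1}\lambda([W,Y])a'(s)$ for every smooth $a$ which is bounded with all its derivatives. So multiplication by $a$ has norm $\lesssim|\lambda|^{C_r}\|a\|_{C^r}$ on $H^r\cap L^2_\lambda$. Writing $f_\lambda=(1+s^2)^{-N}(1+s^2)^Nf_\lambda$ with $N$ large, we see that the $H^r$ norms of both integrands decay faster than any power of $|t|$ and $|\lambda|$. Hence $\sum u_\lambda$ is smooth.
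\end{proof}

\begin{lemma}\label{lem:red}
Let $X$ be Diophantine and let $f$ be smooth, of zero average.
\begin{enumerate}
\item[(a)] There is $r$ such that $\|I_Tf\|_2\lesssim T^{1/2}\|f\|_{C^r}$ for $T>0$, and
\[
\big\|\sup\nolimits_{|T|\le N}|I_Tf|\,\big\|_2\lesssim N^{0.55}\|f\|_{C^r}\qquad\text{for }N\ge1 .
\]
\item[(b)] If $f$ is not a coboundary, then for some $i\ge2$ it is cohomologous to its conditional expectation on $M_i$, and the latter is non-degenerate on $M_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (b) and the first bound follow by induction on $k$ from $f=f_0+f_*$, Lemma \ref{lem:Y}, \eqref{eq:L2} and the toral case. For the second bound, split $[0,T]$ into dyadic intervals of distinct lengths $2^j\ge1$ and a remainder of length at most $1$. For each $j$, the maximum of the integrals over the $O(N2^{-j})$ possible intervals has $L^2$ norm $O(N^{1/2})$.
\end{proof}

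\subsection{Theta functions}
Let $\zeta(s)=(2|\hbar|)^{1/4}e^{-\pi|\hbar|s^2}$, so that $\langle\pi(u)\zeta,\zeta\rangle=e^{-\pi|\hbar||u|^2/2}$. In the Schwartz space $\cS=\cS(\R)$ we have the inversion formula
\begin{equation}\label{eq:inv}
\psi=|\hbar|\int_{\R^2}\langle\psi,\pi(u)\zeta\rangle\,\pi(u)\zeta\,du .
\end{equation}
The orthogonal projection of $L^2_\lambda$ onto $\zeta\otimes K_\lambda$ is $\Pi=|\hbar|\int e^{-\pi|\hbar||u|^2/2}\pi(u)\,du$.

Fix a left-invariant Laplacian. Let $(e_i)_{i\ge1}$ be an orthonormal basis of $\bigoplus_{\lambda\ne0}L^2_\lambda$ of eigenfunctions $e_i\in L^2_{\lambda_i}$, ordered by eigenvalue. By Weyl's law on $M$ and on $M'$, the $i$-th eigenvalue is comparable to $i^{2/\dim M}$. Write $\Pi e_i=\zeta\otimes v_i$, so that $\|v_i\|\le1$.

Let $\cV$ be the family formed by the vectors $v_i$ and $v_i+\imath^av_{i'}$, where $\lambda_i=\lambda_{i'}$ and $0\le a\le3$. Their \emph{complexity} $N(v)$ is $i$ and $\max(i,i')$ respectively. We write $C_v$ for any quantity bounded by $CN(v)^C$. Thus $|\hbar|^{\pm1}\le C_v$ and, for each $r$, $\|\zeta\otimes v\|_{C^r}\le C_v$. By \eqref{eq:inv}, $\psi\otimes v$ is continuous on $M$ for $\psi\in\cS$, and $\psi\mapsto(\psi\otimes v)(x)$ is a tempered distribution for each $x$.

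\begin{lemma}\label{lem:exp}
If $f$ is smooth, then $f_*=\sum_i\psi_i\otimes v_i$ uniformly on $M$, where every Schwartz seminorm of $\psi_i$ decays faster than any power of $i$.
\end{lemma}
\begin{proof}
Put $\psi_i(s)=\langle f_{\lambda_i}(s),v_i\rangle$. The $v_i$ with $\lambda_i=\lambda$ form a Parseval frame of $K_\lambda$, so the identity holds in $L^2$. Let $a_i(u)=\langle\psi_i,\pi(u)\zeta\rangle$. The $\psi_i$ are the components of the Schwartz functions $f_\lambda$, so $|a_i(u)|\lesssim(1+|u|)^{-N}$ for every $N$, uniformly in $i$. Also $a_i(u)=\langle\Pi\pi(-u)f_{\lambda_i},e_i\rangle$, whence $|a_i(u)|\lesssim i^{-N}(1+|u|)^{C_N}$. The geometric mean of these bounds gives rapid decay in both $i$ and $u$. Now apply \eqref{eq:inv}.
\end{proof}

\subsection{The rescaling}
Put $X_\beta=X+\beta Y$, so that $[X_\beta,Y]=Z$. For $n>0$ let
\[
g_{n,\beta}(t,\gamma)=(nt,\;n\beta t+\gamma/n),\qquad U_{n,\beta}\psi(s)=n^{-1/2}e(-\hbar\beta s^2/2)\,\psi(s/n).
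\]
Then $x\cdot g_{n,\beta}(t,\gamma)=x\exp(t\,nX_\beta+\gamma\,Y/n)$. Direct computation gives
\begin{equation}\label{eq:U}
U_{n,\beta}\pi(u)=\pi(g_{n,\beta}u)U_{n,\beta},\qquad U_{n,\beta}U_{L,b}=U_{nL,\beta+b/n^2},
\end{equation}
and the $g_{n,\beta}$ obey the same composition law. The operator $U_{1,-\beta}$ carries our model to the Schr\"odinger model of $(X_\beta,Y,Z)$. The invariant distribution scales by $n^{1/2}$: we have $\int U_{n,0}\psi=n^{1/2}\int\psi$.

\section{A contraction inequality}\label{sec:contr}

In this section we attach a height to a tempered distribution and show that it contracts on average under the rescaling. No nilmanifold is involved. We take $|\hbar|=1$, and all constants are absolute.

Fix $\sigma\in[0,4]$. Let $\varpi(t,\gamma)=\frac14e^{-|t|-|\gamma|}$. For $\rho\ge1$ let $G_\rho$ be the Gaussian probability measure on $\R^2$ with Fourier transform $e^{-\pi(\rho^2-1)|\xi|^2/2}$; in particular $G_1$ is the Dirac mass at $0$. The letters $\rho,s,L,R,S$ denote powers of $2$.

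\begin{definition}
Let $\theta$ be a tempered distribution for which $\Theta(u)=\theta(\pi(u)\zeta)$ is bounded. Its \emph{height} at radius $R$ is
\[
\cH_R[\theta]=\int V_R[\theta](Ru)\,\varpi(u)\,du,\quad\text{where}\quad V_R[\theta]=\sum_{1\le\rho\le R}\rho^{1/2}\big((|\Theta|^2-\sigma)*G_\rho\big)^2 .
\]
\end{definition}

\begin{theorem}\label{thm:contr}
Let $L\ge1$, $R\ge2$ and $S=(LR)^6$. Let $b$ run through the $L^2$ points of $L^{-2}\Z\cap[0,1)$. Then
\[
\frac1{L^2}\sum_b\int V_R[\theta\circ U_{L,b}]\big(g_{L,b}^{-1}Su\big)\,\varpi(u)\,du\lesssim(\log R)\big(1+L^{-1/2}\cH_S[\theta]\big).
\]
\end{theorem}

We first recall two identities. For $\eta\in L^2(\R)$ let $A_\eta(\xi)=\langle\pi(\xi^\perp)\eta,\eta\rangle$, where $\xi\mapsto\xi^\perp$ is a rotation by a right angle. Apply Moyal's orthogonality relations to the pairs $(\psi,\eta)$ and $(\pi(\xi^\perp)\psi,\pi(\xi^\perp)\eta)$. For the appropriate sense of rotation they give
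\begin{equation}\label{eq:Moyal}
\int|\langle\pi(u)\psi,\eta\rangle|^2e(-\xi\cdot u)\,du=A_\eta(\xi)\overline{A_\psi(\xi)} .
\end{equation}
With $\psi=\eta$, this says that $|A_\eta|^2$ is its own Fourier transform, up to the rotation. Therefore
\begin{equation}\label{eq:dual}
\int|A_\eta|^2e^{-\pi|\xi|^2/s^2}d\xi=s^2\int|A_\eta|^2e^{-\pi s^2|\xi|^2}d\xi .
\end{equation}
By \eqref{eq:U}, we also have $A_{U\zeta}(\xi)=e^{-\pi|g^T\xi|^2/2}$ for $(g,U)=(g_{L,b},U_{L,b})$.

\begin{proof}[Proof of Theorem \ref{thm:contr}]
Put $B=1+\cH_S[\theta]$ and $\chi(u)=(S^{-2}\varpi(u/S))^{1/4}$. Then $\|\chi\|_4=1$, $\|\chi\Theta\|_4^4\lesssim B$, and
\begin{equation}\label{eq:chi}
|\chi^p(u)-\chi^p(u')|\le\chi^p(u')\big(e^{|u-u'|/S}-1\big),\qquad p=1,2 .
\end{equation}
We treat two cases together: either $(g,U)=(g_{L,b},U_{L,b})$ and $\rho\le R$, or $(g,U)$ is the identity and $\rho\le LR$. In both cases $\rho\|g\|\le2LR$. Set
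\[
\Theta_U(u)=\theta(\pi(u)U\zeta),\qquad D_{U,\rho}=\big\|\chi^2\cdot\big((|\Theta_U|^2-\sigma)*g_*G_\rho\big)\big\|_2 .
\]
We must bound the average over $b$ of $\sum_{\rho\le R}\rho^{1/2}D_{U,\rho}^2$, and we know that $D^2_{{\rm Id},\rho}\le B\rho^{-1/2}$.

\emph{Step 1: localisation.} Since $\chi\Theta\in L^2(\R^2)$, there is $\eta\in L^2(\R)$ such that
\[
\langle\psi,\eta\rangle=\int\chi(u')\Theta(u')\langle\psi,\pi(u')\zeta\rangle\,du'\qquad\text{for all }\psi .
\]
Let $\Theta'_U(u)=\langle\pi(u)U\zeta,\eta\rangle$. By \eqref{eq:inv}, $\Theta_U$ and $\Theta_U'$ are the images of $\Theta$ and $\chi\Theta$ under the integral operator with kernel $\langle\pi(u)U\zeta,\pi(u')\zeta\rangle$. By \eqref{eq:Moyal}, the modulus of this kernel is a Gaussian in $u-u'$, bounded by $\exp(-c|u-u'|^2/L^2)$. Young's inequality and \eqref{eq:chi} give
\[
\|\chi\Theta_U\|_4+\|\Theta'_U\|_4\lesssim L^2B^{1/4},\qquad\|\Theta'_U-\chi\Theta_U\|_4\lesssim L^3S^{-1}B^{1/4}.
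\]
Let $\kappa$ be a centred Gaussian measure with standard deviations $O(LR)$. Then \eqref{eq:chi} also gives
\[
\|(\chi^2F)*\kappa-\chi^2(F*\kappa)\|_2\lesssim LRS^{-1}\|\chi^2F\|_2 .
\]
We apply this to $F=|\Theta_U|^2$ with $\kappa=g_*G_\rho$, and to $F=\sigma$ with the Gaussian $\kappa'$ whose Fourier transform is $e^{-\pi\rho^2|g^T\xi|^2/2}$. It follows that $D_{U,\rho}$ differs from
\[
\big\||\Theta'_U|^2*g_*G_\rho-(\sigma\chi^2)*\kappa'\big\|_2
\]
by $O(L^5RS^{-1}B^{1/2})$. Define the measure $d\nu=|A_\eta-\sigma\widehat{\chi^2}|^2d\xi$, which does not depend on $U$. By \eqref{eq:Moyal} and Plancherel's theorem,
\begin{equation}\label{eq:D}
D_{U,\rho}=\Big(\int e^{-\pi\rho^2|g^T\xi|^2}d\nu\Big)^{1/2}+O\big(B^{1/2}/(LR)\big).
\end{equation}

\emph{Step 2: the mass of balls.} In the identity case, \eqref{eq:D} gives $\int e^{-\pi\rho^2|\xi|^2}d\nu\lesssim B\rho^{-1/2}$ for $1\le\rho\le LR$. Hence
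\begin{equation}\label{eq:small}
\nu(|\xi|\le s)\lesssim Bs^{1/2},\qquad (LR)^{-1}\le s\le1 .
\end{equation}
For large balls we use \eqref{eq:dual}. Since $\|\sigma\widehat{\chi^2}\|_2\le4$, for $s\ge1$ we obtain
\begin{equation}\label{eq:large}
\nu(|\xi|\le s)\lesssim s^2\Big(1+\int e^{-\pi s^2|\xi|^2}d\nu\Big)\lesssim s^2\big(1+B\min(s,L)^{-1/2}\big).
\end{equation}

\emph{Step 3: averaging.} We have $g_{L,b}^T\xi=(L(\xi_1+b\xi_2),\xi_2/L)$. We claim that
\begin{equation}\label{eq:avg}
\frac1{L^2}\sum_be^{-\pi\rho^2|g_{L,b}^T\xi|^2}\lesssim\frac{e^{-c\rho^2|\xi|^2/L^2}}{\rho L|\xi|}.
\end{equation}
Split the exponent into two halves. One half gives the Gaussian factor, since $|g_{L,b}^T\xi|\gtrsim|\xi|/L$. The average of the other half is $O((\rho L|\xi|)^{-1}+L^{-2})$. This is immediate if $|\xi_1|\ge2|\xi_2|$, and otherwise follows by comparing the sum with an integral. The term $L^{-2}=(\rho L|\xi|)^{-1}\rho|\xi|/L$ is absorbed by decreasing $c$. This proves \eqref{eq:avg}.

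On the ball $|\xi|\le(\rho L)^{-1}$ we bound the left side of \eqref{eq:avg} by $1$. On the dyadic annuli outside it we use \eqref{eq:avg}. By \eqref{eq:small} and \eqref{eq:large}, the average over $b$ of the integral in \eqref{eq:D} is at most a constant times
\begin{align*}
\sum_{(\rho L)^{-1}\le s\le1}\frac{Bs^{1/2}}{\rho Ls}&+\sum_{s\ge1}\frac{s^2+Bs^{3/2}+BL^{-1/2}s^2}{\rho Ls}\,e^{-c\rho^2s^2/L^2}\\
&\lesssim\rho^{-2}+B(\rho L)^{-1/2}.
\end{align*}
The square of the error in \eqref{eq:D} obeys the same bound. Multiplying by $\rho^{1/2}$ and summing over $\rho\le R$ proves the theorem.
\end{proof}

\section{Height estimates}\label{sec:height}

In this section we prove that the heights are bounded at most scales, outside a set of exponentially small measure in the number of scales. We fix a Diophantine $X$ and an element $Y$ satisfying \eqref{eq:Z}. We give $[0,1)\times M$ the probability measure $\mathbb P=d\beta\otimes\mu$.

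\subsection{Expected height bounds}
For $\beta\in[0,1)$ and integers $j\ge0$, let $\beta_j=4^{-j}\lfloor4^j\beta\rfloor$, $g_j=g_{2^j,\beta_j}$ and $U_j=U_{2^j,\beta_j}$. For $v\in\cV$ let $\ell=\ell_v=|\hbar|^{-1/2}$, and define
\begin{gather*}
\Theta^v_j=(U_j\zeta)\otimes v,\\
V^v_{j,r}(x)=\sum_{\rho=1,2,4,\dots,2^r}\rho^{1/2}\Big(\int|\Theta_j^v|^2(x\cdot\ell g_ju)\,dG_\rho(u)-\|v\|^2\Big)^2 .
\end{gather*}
The latter is a function on $M'$, and it depends on $\beta$ only through $\beta_j$. For $\Phi\ge0$ on $M'$ let
\[
\mathsf A^\beta_{a,b}\Phi(x)=\int\Phi\big(x\exp(atX_\beta+b\gamma Y)\big)\varpi(t,\gamma)\,dt\,d\gamma .
\]
Comparing the kernels, we find that
\begin{equation}\label{eq:comp}
\mathsf A^\beta_{a,b}\Phi\le4\,\mathsf A^{\beta'}_{2a,2b}\Phi\qquad\text{if }|\beta-\beta'|\le b/a .
\end{equation}
Let $\mathsf B_{j,r}=\mathsf A^{\beta_j}_{\ell2^{j+r},\,\ell2^{r-j}}$ and $\cH^v_{j,r}=\mathsf B_{j,r}V^v_{j,r}$.

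The dilation $\psi\mapsto\psi^\ell=\ell^{-1/2}\psi(\cdot/\ell)$ carries the model with $|\hbar|=1$ to ours, turning $\pi(u)$ into $\pi(\ell u)$ and preserving the form of $U_{L,b}$. So $\cH^v_{j,r}(x)$ is the height at radius $2^r$, with $\sigma=\|v\|^2$, of the distribution $\psi\mapsto(U_j\psi^\ell\otimes v)(x)$. By \eqref{eq:U}, Theorem \ref{thm:contr} says that for all $x$, $d\ge0$ and $r\ge1$, with $r'=6(d+r)$,
\begin{equation}\label{eq:drift}
\mathbb E\big[\mathsf B_{j,r'}V^v_{j+d,r}(x)\,\big|\,\beta_j\big]\lesssim r\big(1+2^{-d/2}\cH^v_{j,r'}(x)\big).
\end{equation}
Here the expectation is over $\beta$ only, and the constant is absolute.

\begin{lemma}\label{lem:mean}
For all $v\in\cV$, $j\ge0$ and $r\ge1$ we have $\int V^v_{j,r}\,d\mathbb P\le C_vr$.
\end{lemma}
\begin{proof}
The function $|\Theta^v_0|^2-\|v\|^2$ has zero average. A centred Gaussian on $\R$ is a mixture of uniform measures on symmetric intervals. Thus, by Lemma \ref{lem:red}(a), the $G_\rho$-average of this function has $L^2$ norm at most $C_v\rho^{-1/2}$. It follows that $\int\cH^v_{0,r'}\,d\mu\le C_v$ for all $r'$. Now integrate over $x$ the inequality \eqref{eq:drift} from scale $0$ to scale $j$.
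\end{proof}

\subsection{Irregular scales}
Let $\cV_r=\{v\in\cV:N(v)\le2^{\varepsilon_1r}\}$. We fix $\varepsilon_1>0$ so small that, for large $r$, the cardinality of $\cV_r$, the numbers $\ell_v^{\pm1}$ and the constants $C_v$ of Lemma \ref{lem:mean}, for $v\in\cV_r$, are at most $2^{r/1000}$. From now on $r\ge r_0$, where $r_0$ is large.

\begin{definition}
A triple $(v,j,r)$ with $v\in\cV_r$ is \emph{regular} at $(\beta,x)$ if
\begin{equation}\label{eq:reg}
\mathsf A^\beta_{a,b}V^v_{j,r}(x)\le2^{r/100}\quad\text{for all }a=\ell2^{j+p},\ b=\ell2^{q-j},\quad p,q\in\{0,\dots,r+1\}.
\end{equation}
A scale $j$ is \emph{$r_0$-good} at $(\beta,x)$ if all triples $(v,j',r)$ with $r\ge r_0$, $v\in\cV_r$ and $\max(0,j-r)\le j'\le j$ are regular.
\end{definition}

For $j\ge r$, the \emph{parent} of $(v,j,r)$ is $(v,j-r,12r)$. Put $a_*=\ell2^{j+11r-1}$, $b_*=\ell2^{13r-j-1}$, $\Lambda=2^{r/400}$ and $V=V^v_{j,r}$. We define three events. Each requires its inequalities to hold for some $v\in\cV_r$ and some $a,b$ as in \eqref{eq:reg}:
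\begin{align*}
E^1_{j,r}&:\quad\mathsf A^\beta_{a,b}V>\Lambda\,\mathsf A^\beta_{a_*,b}V;\\
E^2_{j,r}&:\quad\mathsf A^\beta_{a_*,b}V>\Lambda\,\mathsf A^\beta_{a_*,b_*}V;\\
E^3_{j,r}&:\quad\mathsf B_{j-r,12r}V>\Lambda\quad\text{and}\quad\cH^v_{j-r,12r}\le4\cdot2^{12r/100}.
\end{align*}
If a triple is irregular and its parent is regular, then one of these events occurs. Indeed, by \eqref{eq:comp} the second inequality in $E^3_{j,r}$ holds, and $\mathsf A^\beta_{a_*,b_*}V\le4\mathsf B_{j-r,12r}V$. So if no event occurs, then $\mathsf A^\beta_{a,b}V\le4\Lambda^3\le2^{r/100}$.

\begin{lemma}\label{lem:prod}
Fix $\alpha\in\{1,2,3\}$ and finitely many pairs $j_i\ge r_i\ge r_0$ such that the windows $[j_i-15r_i,j_i+15r_i]$ are disjoint. Then
\[
\mathbb P\Big(\bigcap_iE^\alpha_{j_i,r_i}\Big)\le\prod_i2^{-r_i/800}.
\]
\end{lemma}
\begin{proof}
Call $E\subset\R$ \emph{$(l,l',p)$-sparse} if, in every dyadic interval of length $l$, the proportion of dyadic subintervals of length $l'$ which meet $E$ is at most $p$. Suppose that $E_i$ is $(l_i,l'_i,p_i)$-sparse, with $l_1\ge l_1'\ge l_2\ge\cdots$. By counting, $\bigcap E_i$ has relative measure at most $\prod p_i$ in every dyadic interval of length $l_1$.

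Let $\alpha=3$ and fix $x$ and $v$. The two inequalities depend only on $\beta_j$ and on $\beta_{j-r}$ respectively. When the second holds, \eqref{eq:drift} with $d=r$ shows that the first has conditional probability $O(r/\Lambda)$. Summing over $v$, we find that the set of $\beta$ in $E^3_{j,r}$ is $(4^{r-j},4^{-j},2^{-r/800})$-sparse. This proves the claim for $\alpha=3$.

Let $\alpha=1$ and fix $\beta,v,a,b$. Let $F(t)$ and $F_*(t)$ be the values of $\mathsf A^\beta_{a,b}V$ and $\mathsf A^\beta_{a_*,b}V$ at $x\exp(tX_\beta)$. They are the convolutions of one non-negative function with $k_a$ and $k_{a_*}$, where $k_a(t)=e^{-|t|/a}/(2a)$. Hence $F$ and $F_*$ vary by bounded factors over distances $a$ and $a_*$ respectively. Since $a\le a_*/2$, we also have $k_{a_*}*F\le2F_*$.

Let $Q$ be an interval of length $a_*$ and let $t_0\in Q$. The average of $F$ on $Q$ is $O(F_*(t_0))$. At every point of $Q$ within distance $a$ of $\{F>\Lambda F_*\}$ we have $F\gtrsim\Lambda F_*(t_0)$. Such points therefore fill a proportion $O(1/\Lambda)$ of $Q$. There are at most $(r+2)^22^{r/1000}$ choices of $v,a,b$. So the set of times at which the orbit visits $E^1_{j,r}$ is $(2^{j+15r},2^{j-15r},2^{-r/800})$-sparse. The claim follows from the invariance of $\mu$.

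For $\alpha=2$ the same argument applies along the flow of $Y$, with the lengths $2^{-j\pm15r}$.
\end{proof}

\subsection{Most scales are good}
Let $\mathcal B(J,r_0,\kappa)$ be the set of $(\beta,x)$ at which at least $\kappa J$ of the scales $0\le j\le J$ are not $r_0$-good.

\begin{theorem}\label{thm:LD}
For every $\kappa\in(0,1)$ there are $r_0$ and $C,\delta>0$ such that $\mathbb P(\mathcal B(J,r_0,\kappa))\le C2^{-\delta J}$ for all $J$.
\end{theorem}
\begin{proof}
We may assume that $J$ is large. By Lemma \ref{lem:mean} and Markov's inequality, the probability that some triple with $j\le J$ and $r\ge\kappa J/10$ is irregular is
\[
\lesssim J\sum_{r\ge\kappa J/10}r^3\,2^{2r/1000-r/100},
\]
which is exponentially small in $J$. Consider a point of $\mathcal B(J,r_0,\kappa)$ outside this event.

Let $j_0\in[\kappa J/2,J]$ be a scale which is not good. Choose an irregular triple $(v,j,r)$ with $j_0-r\le j\le j_0$ and with $r\ge r_0$ maximal. Then $r<\kappa J/10$, so $j\ge r$ and the parent is defined. The parent is regular, by the maximality of $r$. Hence $j_0$ lies in the window of a pair $(j,r)$ for which one of the events $E^\alpha_{j,r}$ occurs.

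For some $\alpha$, the windows of that type therefore cover at least $\kappa J/7$ integers. By Vitali's covering lemma, they include a disjoint family with $\sum r_i\ge\kappa J/1000$. Put $c=1/1600$. By Lemma \ref{lem:prod}, the probability that such a family exists is at most
\[
3\cdot2^{-c\kappa J/1000}\sum_{\text{families}}\ \prod_i2^{-cr_i}\le3\cdot2^{-c\kappa J/1000}\Big(1+\sum_{r\ge r_0}2^{-cr}\Big)^{J+1}.
\]
This is exponentially small if $r_0$ is large enough in terms of $\kappa$.
\end{proof}

Markov's inequality and the Borel--Cantelli lemma, applied for rational $\kappa$, give the following.

\begin{corollary}\label{cor:LD}
For almost every $\beta\in[0,1)$ and every $\kappa\in(0,1)$ there are $r_0$ and $C,\delta>0$ such that $\mu\{x:(\beta,x)\in\mathcal B(J,r_0,\kappa)\}\le C2^{-\delta J}$ for all $J$.
\end{corollary}

\section{Lower bounds on ergodic integrals}\label{sec:lower}

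In this section we show that a good scale produces a hole in the sublevel sets of the ergodic integrals, and we then count the holes. Until \S\ref{ss:proofs} we keep $X$ and $Y$ and fix $\beta$ as in Corollary \ref{cor:LD}. The notation $\phi_t$, $I_T$ and the notion of non-degeneracy refer to $X_\beta$.

\subsection{Estimates at a good scale}
Fix $r_0$ and a non-degenerate function $f=f_*$. Constants may now depend on both. Multiplication by $e(\hbar\beta s^2/2)$ preserves the rapid decay in Lemma \ref{lem:exp}, so we may write
\[
f=\sum_i(U_{1,\beta}\psi_i)\otimes v_i,\qquad c_i=\int\psi_i ,
\]
with $\psi_i$ rapidly decreasing in $\cS$. By Lemma \ref{lem:CE} for $X_\beta$, there is $\lambda_0$ with
\[
v_f:=\sum_{\lambda_i=\lambda_0}c_iv_i\ne0 .
\]
For $n=2^j$ and $\psi,w\in\cS$ define
\begin{gather*}
\theta^i_{x,j}(\psi)=(U_{n,\beta}\psi\otimes v_i)(x),\\
\cI_{x,j}(w,\gamma)=n^{-1/2}\int w(t/n)\,f\big(\phi_t(x\exp(\gamma Y/n))\big)\,dt .
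\end{gather*}
With $\psi_{i,n}(s)=n\psi_i(ns)$, formula \eqref{eq:U} gives
\begin{equation}\label{eq:I}
\cI_{x,j}(w,\gamma)=\sum_i\theta^i_{x,j}\big(\pi(0,\gamma)(w*\psi_{i,n})\big).
\end{equation}
The functions $w*\psi_{i,n}$ decrease rapidly with $i$, uniformly in $n\ge1$. They tend to $c_iw$ in $\cS$ as $n\to\infty$, so only the invariant distributions survive the rescaling.

\begin{lemma}\label{lem:upper}
There is a Schwartz seminorm $\|\cdot\|_\bullet$ such that, if $j$ is good at $x$ and $0\le d\le j$, then
\begin{equation}\label{eq:upper}
\big|\theta^i_{x,j-d}(\pi(t,\gamma)\psi)\big|\lesssim i^C\|\psi\|_\bullet\,2^{d/100}(1+|t|)^{1/3}(1+|\gamma|)^{1/3}.
\end{equation}
Moreover, for $|t|,|t'|,|\gamma|\le R$, the path $P(t)=n^{-1/2}I_{tn}f(x\exp(\gamma Y/n))$ satisfies
\begin{equation}\label{eq:Holder}
|P(t)-P(t')|\le C_R\big(|t-t'|^{1/8}+n^{-1/2}\big).
\end{equation}
\end{lemma}
\begin{proof}
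Put $j'=j-d$, $n'=2^{j'}$, $\Theta=\Theta^{v_i}_{j'}$ and $y=x\cdot g_{n',\beta}(t,\gamma)$. Let $p,q\ge0$ be the least integers with $\ell2^p\ge|t|$ and $\ell2^q\ge|\gamma|$. Let $r$ be the least integer with $r\ge\max(r_0,d,p,q)$ and $v_i\in\cV_r$. By \eqref{eq:inv},
\[
\Theta(y)=\int e^{-\pi|z|^2/2}\,\Theta(y\cdot\ell g_{j'}z)\,dz .
\]
We have $|\Theta|^4\le2V^{v_i}_{j',r}+2$, and the triple $(v_i,j',r)$ is regular. Therefore
\[
|\Theta(y)|^4\lesssim\mathsf A^\beta_{\ell n',\ell/n'}|\Theta|^4(y)\lesssim2^{p+q}\mathsf A^\beta_{\ell n'2^p,\,\ell2^q/n'}|\Theta|^4(x)\lesssim2^{p+q+r/100}.
\]
So $|\Theta(y)|\lesssim i^C2^{d/100}(1+|t|)^{1/3}(1+|\gamma|)^{1/3}$. Now $U_{n',\beta}=U_{j'}U_{1,b}$ for some $b\in[0,1)$. Expanding $U_{1,b}\psi$ by \eqref{eq:inv} gives \eqref{eq:upper}.

For \eqref{eq:Holder} we may assume $0<t'-t\le1$. Take a smooth Whitney decomposition of the indicator function of $[tn,t'n]$, stopped at unit length. It has a remainder of $L^1$ norm $O(1)$. For each $d\le j$ with $2^{-d}\lesssim t'-t$ it has $O(1)$ terms $w(2^{d-j}\cdot-t'')$, where $|t''|\le R2^d$ and $w$ lies in a fixed bounded subset of $\cS$. By \eqref{eq:I} at scale $j-d$ and \eqref{eq:upper}, each such term contributes at most $C_R2^{-d/2+d/100+d/3}\le C_R2^{-d/8}$. Summing over $d$ proves \eqref{eq:Holder}.
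\end{proof}

\begin{lemma}\label{lem:nondeg}
There are $R,\eta,j_0>0$ and a finite set $\mathcal W\subset C_c^\infty(-R,R)$ with the following property. If $j\ge j_0$ is good at $x$, then $|\cI_{x,j}(w,\gamma)|\ge\eta$ for some $w\in\mathcal W$ and some $|\gamma|\le R$.
\end{lemma}
\begin{proof}
\emph{Step 1: the local mass.} Let $j$ be good at $x$, and let $\ell=|\lambda_0(Z)|^{-1/2}$. For a continuous function $\Theta\in L^2_{\lambda_0}$ put
\[
\mathcal M_r(\Theta)=\mathsf A^\beta_{\ell2^{j+r},\,\ell2^{r-j}}\Big[y\mapsto\int|\Theta|^2(y\cdot\ell g_ju)\,dG_{2^r}(u)\Big](x).
\]
This non-negative Hermitian form equals $\int|\Theta(x\cdot g_{n,\beta}u)|^2dm_r(u)$. Here $m_r$ is a probability measure which depends only on $r$ and, continuously, on $b=4^j(\beta-\beta_j)$. It has exponential tails and second moment $O(4^r)$, and its $t$-marginal has density $O(2^{-r})$.

Let $\Theta^f_j=\sum_{\lambda_i=\lambda_0}c_i\Theta_j^{v_i}$. We claim that, uniformly over all good pairs $(x,j)$,
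\begin{equation}\label{eq:mass}
\lim_{r\to\infty}\mathcal M_r(\Theta^f_j)=\|v_f\|^2>0 .
\end{equation}
For $v\in\cV_r\cap K_{\lambda_0}$, the term $\rho=2^r$ in \eqref{eq:reg} and the Cauchy--Schwarz inequality give $|\mathcal M_r(\Theta_j^v)-\|v\|^2|\le2^{-r/5}$. By polarisation, this holds with error $O(2^{-r/5})$ for the partial sum of $v_f$ over $i\le2^{\varepsilon_1r}$. For larger $i$, Lemma \ref{lem:upper} gives $\mathcal M_r(\Theta^{v_i}_j)^{1/2}\lesssim i^C2^r\le i^{C+1/\varepsilon_1}$. Since $(c_i)$ decreases rapidly, \eqref{eq:mass} follows.

\emph{Step 2: a limit.} Suppose that the lemma is false. Then there are good pairs $(x,j)$ with $j\to\infty$ along which $\cI_{x,j}(w,\gamma)\to0$, for all $\gamma$ and all $w$ in a countable dense subset of $\cS$. By \eqref{eq:I} and \eqref{eq:upper}, this holds for all $w\in\cS$. By \eqref{eq:upper}, we may pass to a subsequence along which $b$ converges and each $\theta^i_{x,j}$ converges weakly to a tempered distribution $\theta^i$. The distributions $\theta_\lambda=\sum_{\lambda_i=\lambda}c_i\theta^i$ decrease rapidly with $\lambda$, in the dual of $\|\cdot\|_\bullet$. In the limit, \eqref{eq:I} becomes
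\[
\sum_\lambda\theta_\lambda\big(s\mapsto e(-\lambda(Z)\gamma s)\,w(s)\big)=0\qquad\text{for all }\gamma\in\R,\ w\in\cS .
\]
Let $w\in C_c^\infty(\R\setminus\{0\})$ and $a\in C_c^\infty(\R)$. Apply this identity to $|s|a(\gamma s)w(s)$ and integrate over $\gamma$. We get $\sum_\lambda\hat a(\lambda(Z))\theta_\lambda(w)=0$. As $a$ is arbitrary, the finite measure $\sum_\lambda\theta_\lambda(w)\delta_{\lambda(Z)}$ vanishes. The numbers $\lambda(Z)$ are distinct by \eqref{eq:Z}. Hence $\theta_{\lambda_0}$ is supported at $0$.

Along our sequence, $\Theta_j^f(x\cdot g_{n,\beta}u)$ converges to $\Theta_\infty(u)=\theta_{\lambda_0}(\pi(u)U_{1,-b}\zeta)$. The function $\Theta_\infty(0,\gamma)$ is a polynomial in $\gamma$ whose degree is the order of $\theta_{\lambda_0}$. By \eqref{eq:upper} it is $O((1+|\gamma|)^{1/3})$. So $\theta_{\lambda_0}$ is a multiple of the Dirac mass, and $|\Theta_\infty(t,\gamma)|\lesssim\zeta(t)$. By dominated convergence, for each $r$ the limit of $\mathcal M_r(\Theta_j^f)$ along the sequence is $O(2^{-r})$. This contradicts \eqref{eq:mass}.
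\end{proof}

\begin{definition}
Let $D$ be a positive integer. A point $y$ is \emph{$(j,D)$-active} if, for every $c\in\mathbb C$, the interval $[-2^{j+D},2^{j+D}]$ contains a closed interval of length $2^{j-D}$ on which $|I_tf(y)-c|\ge2^{j/2-D}$.
\end{definition}

The active points form a closed set.

\begin{proposition}\label{prop:active}
There are $D$ and $j_1$ with the following property. If $j\ge j_1$ is good at $x$, then $[-2^{-j+D},2^{-j+D}]$ contains an interval of length $2^{-j-D}$ of numbers $\gamma$ for which $x\exp(\gamma Y)$ is $(j,D)$-active.
\end{proposition}
\begin{proof}
By \eqref{eq:I} and \eqref{eq:upper}, $\partial_\gamma\cI_{x,j}(w,\gamma)$ is bounded for $w\in\mathcal W$ and $|\gamma|\le R$. So for some $w\in\mathcal W$ we have $|\cI_{x,j}(w,\gamma)|\ge\eta/2$ on a subinterval of $[-R,R]$ of length bounded below. For such $\gamma$ and any $c$, we have $\cI_{x,j}(w,\gamma)=-\int w'(t)(P(t)-c)\,dt$. Hence $|P(t)-c|\gtrsim1$ at some $t\in[-R,R]$. By \eqref{eq:Holder}, for large $j$ this persists on an interval of length bounded below.
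\end{proof}

\subsection{Counting holes}

\begin{lemma}\label{lem:porous}
Given a positive integer $D$ and $\kappa>0$, there are $\kappa',\delta,C>0$ with the following property. Let $\mathcal J$ be a set of $m$ consecutive integers, and let $E_j,F_j\subset\R$, $j\in\mathcal J$, be Borel sets. Suppose that for each $t\in E_j$ the set $F_j\cap[t-2^{j+D},t+2^{j+D}]$ contains an interval of length $2^{j-D}$. Then, in any interval of length at least $2^{\max\mathcal J}$, the points which belong to at least $\kappa m$ sets $E_j$ and to fewer than $\kappa'm$ sets $F_j$ have relative measure at most $C2^{-\delta m}$.
\end{lemma}
\begin{proof}
We use the two nested grids $\{2^p([0,1)+q+(-1)^pa):p,q\in\Z\}$, with $a=0$ and $a=1/3$. Every interval of length $2^{j+D+1}$ lies in an interval of length $2^{j+D+3}$ of one of them. Put $D'=2D+4$, and fix a grid and a residue class of $j$ modulo $D'$. Call a grid interval of length $2^{j+D+3}$ \emph{marked} if one of its $2^{D'}$ grid subintervals of length $2^{j-D-1}$ lies in $F_j$. In each marked interval choose one such subinterval, its \emph{target}.

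Let $N(t)$ and $N'(t)$ count the marked intervals and the targets which contain $t$. Let $z=1-2^{-D'-1}$. Averaging successively from the smallest scale, we see that $2^{-N'}z^{-N}$ has mean $1$ on each grid interval of the largest length. So the set where $N\ge\kappa m/(2D')$ and $N'<\kappa'm$ has relative measure at most $2^{\kappa'm}z^{\kappa m/(2D')}$. For small $\kappa'$ this is exponentially small. Each point in the statement belongs to this set for one of the $2D'$ choices of grid and class.
\end{proof}

\begin{proposition}\label{prop:avg}
Let $f=f_*$ be non-degenerate and let $0<\varepsilon<1/2$. There is $\delta>0$ such that, for $N\ge1$,
\[
\frac1N\int_0^N\mu\big\{|I_hf|\le N^{1/2-\varepsilon}\big\}\,dh\lesssim N^{-\delta}.
\]
\end{proposition}
\begin{proof}
Let $2^J\le N<2^{J+1}$ with $J$ large. Let $\mathcal J=\Z\cap[(1-\varepsilon)J,J]$, a set of $m\ge\varepsilon J$ integers. Take $r_0$ from Corollary \ref{cor:LD} with $\kappa=\varepsilon/2$, and then $D$ from Proposition \ref{prop:active}. Outside a set of measure $O(N^{-\delta})$, at least half of the scales in $\mathcal J$ are good.

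Apply Lemma \ref{lem:porous} along the orbits of $Y$, with index set $-\mathcal J$, to the sets of good and of active points. Since $\mu$ is invariant, there is $\kappa'>0$ such that the set $\Omega$ of points which are $(j,D)$-active for at least $\kappa'm$ values $j\in\mathcal J$ has measure $1-O(N^{-\delta})$.

Now fix $x$ and apply the lemma again, with $\kappa'$ in place of $\kappa$, to
\[
E_j=\{h:\phi_hx\text{ is $(j,D)$-active}\},\qquad F_j=\{h:|I_hf(x)|\ge2^{j/2-D}\}.
\]
Its hypothesis holds because $I_{h+t}f(x)=I_hf(x)+I_tf(\phi_hx)$. If $|I_hf(x)|\le N^{1/2-\varepsilon}$, then $h$ belongs to no $F_j$. Hence those such $h\in[0,N]$ with $\phi_hx\in\Omega$ have measure $O(N^{1-\delta})$. Integrating over $x$ completes the proof.
\end{proof}

\subsection{Bounds at all times}

\begin{theorem}\label{thm:beta}
Let $X$ be Diophantine and let $Y$ satisfy \eqref{eq:Z}. For almost every $\beta\in[0,1)$, the flow of $X_\beta$ satisfies \eqref{eq:lower} for every non-degenerate $f$ and every $\varepsilon>0$.
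\end{theorem}
\begin{proof}
For every real smooth function $q$, every $W\in\g$ and all $a,b>0$, we have
\begin{equation}\label{eq:sub}
\mu\{|q|\le2a\}\le\mu\{|Wq|\le b\}+Cab^{-2}\|W^2q\|_1 .
\end{equation}
To see this, let $\chi_1$ be smooth, bounded and non-decreasing, with $\chi_1'\ge1$ on $[-2,2]$. Let $\chi_2\ge0$ be smooth, equal to $0$ near $0$ and to $1$ outside $[-1,1]$. Integration by parts gives
\[
\int\chi_1'(q/a)\chi_2(Wq/b)\,d\mu=-a\int\chi_1(q/a)\,W\Big(\frac{\chi_2(Wq/b)}{Wq}\Big)d\mu ,
\]
and \eqref{eq:sub} follows.

Passing to the real or the imaginary part, we may assume that $f$ is real. For small $\varepsilon$ put $N=T^{1-2\varepsilon}$, $a=N^{1/2-3\varepsilon}$, $b=\frac12N^{1/2-\varepsilon}$ and $E=\{|I_Tf|\le a\}$. Let
\[
q_h=I_Tf\circ\phi_h-I_Tf=I_hf\circ\phi_T-I_hf .
\]
The Cauchy--Schwarz inequality for $N^{-1}\int_0^N1_E\circ\phi_h\,dh$ gives
\[
\mu(E)^2\le\frac2N\int_0^N\mu(E\cap\phi_{-h}E)\,dh\le\frac2N\int_0^N\mu\{|q_h|\le2a\}\,dh .
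\]
Take $W=Y/T$, and note that $Y(f\circ\phi_t)=(Yf-tZf)\circ\phi_t$. We estimate the terms containing $Z$ by \eqref{eq:L2}, and the others trivially. For $0\le h\le N$ this gives
\[
\|Wq_h+I_h(Zf)\circ\phi_T\|_2\lesssim N^{3/2}/T,\qquad\|W^2q_h\|_2\lesssim N^{1/2}.
\]
By \eqref{eq:sub} and Chebyshev's inequality,
\[
\mu\{|q_h|\le2a\}\le\mu\{|I_h(Zf)|\le N^{1/2-\varepsilon}\}+O(T^{-2\varepsilon}+N^{-\varepsilon}).
\]
Proposition \ref{prop:avg} applies to $Zf$, by Lemma \ref{lem:CE}. Thus $\mu(E)\lesssim T^{-\delta}$. Since $a\ge T^{1/2-4\varepsilon}$, the theorem follows.
\end{proof}

\subsection{Proofs of the lower bounds}\label{ss:proofs}
Call $X$ \emph{typical on $M$} if it is Diophantine and \eqref{eq:lower} holds for all non-degenerate $f$ on $M$ and all $\varepsilon>0$.

\begin{proposition}\label{prop:typ}
Almost every $X$ is typical on $M$. If $k\ge3$ and $\g$ has an Abelian ideal $\mathfrak a$ of codimension one, then every Diophantine $X$ is typical on $M$.
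\end{proposition}
\begin{proof}
Let $\mathcal N$ be the set of $X$ for which there is $f\in C^\infty(M)$ such that $\|I_Tf_*\|_2$ is unbounded and \eqref{eq:lower} fails for some $\varepsilon$. It is the projection of a Borel subset of $\g\times C^\infty(M)$, so it is Lebesgue measurable. By Lemma \ref{lem:Y} and Theorem \ref{thm:beta}, $X+\beta Y\notin\mathcal N$ for almost every $(X,Y,\beta)$. By Fubini's theorem $\mathcal N$ is a null set. By \eqref{eq:var} and Lemma \ref{lem:CE}, every Diophantine $X\notin\mathcal N$ is typical.

For the second claim, take $Y$ as in Lemma \ref{lem:Y}. Then $Y\in\g_2\subset\mathfrak a$ and $[X,Y]\ne0$. So $X\notin\mathfrak a$ and $\g_2=[X,\mathfrak a]$. Write $Y=[X,W]$ with $W\in\mathfrak a$. Then $X_\beta=\Ad(e^{-\beta W})X$. Thus the flows of all the $X_\beta$ are conjugate by right translations, which preserve $\mu$ and commute with $f\mapsto f_*$. Theorem \ref{thm:beta} now gives the claim.
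\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower} and of \eqref{eq:lower} in Theorem \ref{thm:QA}]
For almost every $X$, the projection of $X$ is typical on $M_i$ for all $i\ge2$. In the setting of Theorem \ref{thm:QA}, it is typical for all $i\ge3$. Ergodic integrals of coboundaries are bounded, so both statements follow from Lemma \ref{lem:red}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Weyl}]
We use the standard reduction described in \cite[\S\S2.2--2.3]{FF14}. The skew-shift of $\mathbb T^k$ with frequency $k!\,a_k$ is the return map, with return time $1$, of a Diophantine nilflow on a $k$-step quasi-Abelian nilmanifold. There is a smooth $f=f_*$ such that $I_Nf$ differs by $O(1)$ from the Weyl sum attached to the last visit to the section. Under $\mu$, the phase of this sum is $a_kn^k$ plus a Haar distributed polynomial sequence of degree less than $k$, modulo $1$. The sum has $L^2$ norm $N^{1/2}$, so $f$ is non-degenerate. Now apply Proposition \ref{prop:typ}.
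\end{proof}

\section{Bounds on correlations}\label{sec:mix}

In this section we derive polynomial mixing from the lower bounds, first for non-degenerate $\tau$ and then along the tower of central extensions. Throughout, $X$ is Diophantine and $Y,Z$ satisfy \eqref{eq:Z}.

\subsection{Shearing}
We have $\tp_tx=\phi_Tx$, where $T=T(x,t)$ solves $I_T\tau(x)=t$ and is comparable to $t$. Repeated differentiation of this equation shows that each $C^r$ norm of $\tp_t$ grows at most polynomially in $t$. For $W\in\g$ it gives
\begin{equation}\label{eq:push}
\begin{gathered}
D\tp_t(W)=\Ad(e^{-TX})W+s^W_t\tilde X,\\
s_t^W=(\tau\circ\tp_t)\,WT=-\int_0^T\big(\Ad(e^{-rX})W\big)\tau\circ\phi_r\,dr .
\end{gathered}
\end{equation}
Also $\int_0^tF\circ\tp_r\,dr=I_T(\tau F)$. So Lemma \ref{lem:red}(a) gives, for $t\ge1$,
\begin{equation}\label{eq:erg}
\Big\|\frac1t\int_0^tF\circ\tp_r\,dr-\int F\,d\mu_\tau\Big\|_2\lesssim t^{-0.45}\|F\|_{C^r}.
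\end{equation}

Let $P(m)$ be the statement that \eqref{eq:mix} holds for some $\delta>0$, with some $C^r$ norm in place of the Lipschitz norm. Thus $P(1)$ is trivial. By mollification, $P(m)$ implies \eqref{eq:mix} with a smaller $\delta$. By expansion in eigenfunctions, $P(m)$ extends from products $F_1\otimes\dots\otimes F_m$ to all smooth functions on $M^m$, with a larger $r$. Below we assume $\Delta\ge1$, and the exponents $r$ and $\delta$ may change from line to line.

\begin{proposition}\label{prop:top}
If $X$ is typical on $M$ and $\tau$ is non-degenerate, then $P(m)$ holds for all $m$.
\end{proposition}
\begin{proof}
\emph{Step 1: the size of the shear.} Let
\[
s_t=s^Z_t=-I_T(Z\tau)=-\int_0^t(Z\tau/\tau)\circ\tp_r\,dr .
\]
Then $\tilde Xs_t$ is bounded, and $Zs_t=-I_T(Z^2\tau)-s_t\cdot(Z\tau/\tau)\circ\tp_t$. By Lemma \ref{lem:red}(a),
\begin{equation}\label{eq:s}
\|s_t\|_2+\|Zs_t\|_2+\|T-t\|_2\lesssim(1+t)^{0.55}.
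\end{equation}
Outside a set of measure $O(t^{-\delta})$ we have
\[
|T-t|\le t^{0.6},\qquad\sup_{|h|\le t^{0.6}}|I_h(Z\tau)\circ\phi_t|\le t^{0.4},\qquad|I_t(Z\tau)|\ge2t^{0.4}.
\]
These follow from \eqref{eq:s}, from Lemma \ref{lem:red}(a), and from \eqref{eq:lower} for $Z\tau$. Hence $|s_t|\ge t^{0.4}$ outside this set.

\emph{Step 2: approximate invariance.} Assume $P(m')$ for all $m'<m$. We may then suppose that the $F_i$ are real, have zero $\mu_\tau$-average, and have $C^r$ norm at most $1$ for a large $r$. We may also take $t_1=0$, and we put $t=t_m\ge\Delta$. Define the following functions of $x$:
\[
y=(\tp_{t_i}x)_{i\ge2},\quad s=(s_{t_i})_{i\ge2},\quad N=(|s|^2+t^{0.8})^{1/2},\quad\vartheta=s/N .
\]
Then $|\vartheta|\le1$, and $|\vartheta|\ge1/2$ outside a set of measure $O(t^{-\delta})$. Moreover $|\tilde X\vartheta|\lesssim t^{-0.4}$ and $|ZN|+N|Z\vartheta|\lesssim|Zs|$. For $b\ge0$ let
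\[
\Phi_b(y,\vartheta)=\prod_{i\ge2}F_i(\tp_{b\vartheta_i}y_i),\qquad K(b)=\int F_1\,\Phi_b(y,\vartheta)\,d\mu_\tau .
\]
We have to bound $K(0)$. By \eqref{eq:push},
\[
\partial_b\Phi_b=N^{-1}Z\big[\Phi_b(y,\vartheta)\big]+O\big((1+b)^C(N^{-1}+|Zs|N^{-2})\big).
\]
Integrating by parts and using \eqref{eq:s}, we get $|K'(b)|\lesssim(1+b)^Ct^{-1/4}$. Let $B=\Delta^\alpha$ with $\alpha>0$ small. Averaging over $b\in[0,B]$ and applying the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:K}
K(0)^2\lesssim\Delta^{-1/4}+\int\Psi(y,\vartheta)\,d\mu_\tau,\qquad\Psi=\Big(\frac1B\int_0^B\Phi_b\,db\Big)^2 .
\end{equation}

\emph{Step 3: $y$ and $\vartheta$ are nearly independent.} Let $\Phi$ be a function on $M^{m-1}$ with zero $\mu_\tau^{m-1}$-average and $\|\Phi\|_{C^r}\le1$. Let $\Phi^A$ be its average along the diagonal flow over the times $[0,A]$. By the invariance of $\mu_\tau$, for $\xi\in\R^{m-1}$,
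\[
\int\Phi(y)e(\xi\cdot\vartheta)\,d\mu_\tau=\int\Phi^A(y)e(\xi\cdot\vartheta)\,d\mu_\tau+O(|\xi|At^{-0.4}).
\]
By $P(m-1)$, we have $\int|\Phi^A(y)|^2d\mu_\tau=\int|\Phi^A|^2d\mu_\tau^{m-1}+O(A^C\Delta^{-\delta})$. The last integral is $O(A^{-\delta})$. This is \eqref{eq:erg} if $m=2$. If $m\ge3$, it holds because $P(2)$ makes the product flow polynomially mixing. Taking for $A$ a small power of $\Delta$, we get
\[
\Big|\int\Phi(y)e(\xi\cdot\vartheta)\,d\mu_\tau\Big|\lesssim(1+|\xi|)\Delta^{-\delta},
\]
where $\delta$ does not depend on $\alpha$.

Let $\bar\Psi(\vartheta)=\int\Psi(\cdot,\vartheta)\,d\mu_\tau^{m-1}$. Multiply $\Psi-\bar\Psi$ by a cut-off in $\vartheta$ equal to $1$ on the unit ball, and expand in a Fourier series in $\vartheta$. The last bound gives
\[
\int\Psi(y,\vartheta)\,d\mu_\tau=\int\bar\Psi(\vartheta)\,d\mu_\tau+O(B^C\Delta^{-\delta}).
\]
Finally,
\[
\bar\Psi(\vartheta)=\frac1{B^2}\int_0^B\!\!\int_0^B\prod_{i\ge2}\langle F_i\circ\tp_{(b-b')\vartheta_i},F_i\rangle_{\mu_\tau}\,db\,db'
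\]
is $O(B^{-\delta})$ when $|\vartheta|\ge1/2$, by \eqref{eq:erg} if $m=2$ and by $P(2)$ if $m\ge3$. For small $\alpha$, \eqref{eq:K} now yields $P(m)$.
\end{proof}

\subsection{Central extensions}

\begin{proposition}\label{prop:lift}
Suppose that $\tau$ is a function on $M'$. If the time-change on $M'$ satisfies $P(m)$, then so does the time-change on $M$.
\end{proposition}
\begin{proof}
Let $F\in L^2_\lambda$ be smooth, with $\lambda\ne0$. Since $Z\tau=0$, formula \eqref{eq:push} gives $s^Y_t=-I_T(Y\tau)$ and
\[
2\pi\imath\hbar\,T\cdot F\circ\tp_t=(YF)\circ\tp_t+s_t^Y\,(\tilde XF)\circ\tp_t-Y(F\circ\tp_t).
\]
Multiply by $F'\tau/T$ and integrate the last term by parts. By Lemma \ref{lem:red}(a) and \eqref{eq:Z}, for $t\ge1$,
\begin{equation}\label{eq:wrap}
\Big|\int F\circ\tp_t\cdot F'\,d\mu_\tau\Big|\lesssim|\lambda|^Ct^{-0.45}\|F\|_{C^1}\|F'\|_{C^1}.
\end{equation}

It is enough to prove $P(m)$ for $F_i\in L^2_{\lambda_i}$, with a constant polynomial in the $\lambda_i$. If all $\lambda_i$ vanish, this is the hypothesis. Otherwise, average along the flow over $[0,A]$ and apply the Cauchy--Schwarz inequality:
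\[
\Big|\int\prod_iF_i\circ\tp_{t_i}\,d\mu_\tau\Big|^2\le\frac1{A^2}\int_0^A\!\!\int_0^A\!\int\prod_i\big(F_i\circ\tp_{a-a'}\cdot\bar F_i\big)\circ\tp_{t_i}\,d\mu_\tau\,da\,da' .
\]
The flow $\tp$ commutes with $G_k$, so the functions in parentheses are defined on $M'$. By the hypothesis, the inner integral equals $\prod_i\langle F_i\circ\tp_{a-a'},F_i\rangle_{\mu_\tau}$ up to an error $O(A^C\Delta^{-\delta}\prod_i\|F_i\|^2_{C^r})$. We apply \eqref{eq:wrap} to a factor with $\lambda_i\neq0$, and take for $A$ a small power of $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix} and of \eqref{eq:mix} in Theorem \ref{thm:QA}]
By Lemma \ref{lem:red}(b), $\tau=\tau'+Xu$, where $u$ is real and smooth and $\tau'>0$ is non-degenerate on some $M_i$. Here $i\ge2$, and $i\ge3$ in the setting of Theorem \ref{thm:QA}. Let $\tp'$ be the time-change defined by $\tau'$. The diffeomorphism $x\mapsto\tp'_{u(x)}(x)$ conjugates $\tp$ to $\tp'$, and it maps $\mu_\tau$ to $\mu_{\tau'}$ by unique ergodicity. By Proposition \ref{prop:typ} we may assume that the projection of $X$ is typical on $M_i$. Proposition \ref{prop:top} gives $P(m)$ on $M_i$, and Proposition \ref{prop:lift} lifts it successively to $M_{i+1},\dots,M_k=M$.
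\end{proof}

\section{A Diophantine nilflow without mixing time-changes}\label{sec:example}

In this section we prove Theorem \ref{thm:example}. The direction of the flow will be extremely close, at every scale, to a rational Lagrangian plane.

Let $\omega$ be the standard symplectic form on $\R^4$. Let $G=\R^4\times\R$, with the product $(p,z)(p',z')=(p+p',z+z'+\omega(p,p'))$, and let $\Gamma=\Z^4\times\Z$.

\subsection{The frequency vector}
Choose independent $v_1,v_2\in\Z^4$ with $\omega(v_1,v_2)=0$ and $|v_2|\ge2$. Suppose that $v_{n-1},v_n$ are independent and $\omega$-orthogonal, and put $q_n=|v_n|$. The kernel of $\omega(v_n,\cdot)$ is spanned by integer vectors of norm at most $q_n$. So one of these, $w_n$, satisfies $\omega(v_{n-1},w_n)\ne0$. Set
\[
v_{n+1}=\lceil q_n^{400}\rceil v_n+w_n .
\]
Then $\omega(v_n,v_{n+1})=0$ and $\omega(v_{n-1},v_{n+1})\ne0$, so the construction continues. Any four consecutive vectors are independent, because the Pfaffian of their $\omega$-Gram matrix is non-zero. We have $q_{n+1}\asymp q_n^{401}$, and $v_n/q_n$ converges to a unit vector $\xi$ with $|\xi-v_n/q_n|\lesssim q_n^{-400}$.

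The element $X=(\xi,0)$ is Diophantine. Indeed, let $l\in\Z^4\setminus\{0\}$, and let $n$ be minimal with $q_n\ge C|l|$, where $C$ is large. For some $n'\in\{n,\dots,n+3\}$ we have $|l\cdot v_{n'}|\ge1$. Hence $|l\cdot\xi|\ge1/(2q_{n'})\gtrsim|l|^{-401^4}$.

\subsection{The transfer function}

\begin{lemma}\label{lem:sparse}
Let $f=f_*$ be smooth and let $w\in C^\infty_c(\R)$. For $T\ge1$ we have $\int w(t/T)f\circ\phi_t\,dt=O(1/T)$ outside a set of measure $O(T^{-1/4})$.
\end{lemma}
\begin{proof}
For large $T$ choose $n$ with $q_n^{100}\le T<q_{n+1}^{100}$. Write $\xi'=v_{n+1}/q_{n+1}=\alpha_1v_n+\alpha_2w_n$. Since $|\xi-\xi'|\lesssim T^{-4}$, the element $(t\xi',0)^{-1}(t\xi,0)$ is $O(T^{-2})$ for $|t|\lesssim T$. So replacing $\xi$ by $\xi'$ changes the integral by $O(1/T)$.

Let $x=\Gamma(p,z)$ with $p\in[0,1)^4$. Let $f_m$, $m\ne0$, be the component of $f$ with central character $e(mz)$. For $v\in\Z^4$ we have $(p,z)(v,0)=(v,0)(p,z)(0,2\omega(p,v))$. Since $\omega(v_n,w_n)=0$, the function
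\[
(a_1,a_2)\mapsto e\big(-2m\,\omega(p,a_1v_n+a_2w_n)\big)\,f_m\big(x\,(a_1v_n+a_2w_n,0)\big)
\]
is therefore $\Z^2$-periodic. For every $N$, its Fourier coefficients satisfy $|c_{m,l}(x)|\lesssim|m|^{-N}(1+|l|/q_n)^{-N}$. Thus
\[
f\big(x\,(t\xi',0)\big)=\sum_{m\ne0}\ \sum_{l\in\Z^2}c_{m,l}(x)\,e\big(t(2m\,\omega(p,\xi')+l\cdot\alpha)\big).
\]
Since $q_n\le T^{1/100}$, the terms with $\max(|m|,|l|)>T^{1/20}$ contribute $O(1/T)$ to the integral. By the decay of $\hat w$, so do the other $O(T^{3/20})$ terms, unless one of their frequencies has modulus at most $T^{-1/2}$. For each term this happens on a set of $p$ of measure $O(T^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
The toral part $f_0$ is a coboundary, so we may assume that $f=f_*$. Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
u_j=-\int_0^\infty\chi(2^{-j}t)\,f\circ\phi_t\,dt .
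\]
Lemma \ref{lem:sparse} applies to $u_{j+1}-u_j$ with $T=2^j$. By the Borel--Cantelli lemma, $u_j$ converges almost everywhere to a function $u$. On the other hand,
\[
Xu_j=f+2^{-j}\int\chi'(2^{-j}t)f\circ\phi_t\,dt
\]
converges uniformly to $f$, by unique ergodicity. Hence $I_tf=u\circ\phi_t-u$ almost everywhere.

Apply this to $f=\tau-1$, with $u$ real. Then $t=T+u(\tp_tx)-u(x)$, where $T=T(x,t)$. So, for $l\in\Z^4\setminus\{0\}$, the function $e(l\cdot p+(l\cdot\xi)u)$ is an eigenfunction of the time-change with eigenvalue $l\cdot\xi\ne0$. Finally, non-trivial time-changes exist by Lemma \ref{lem:CE}, since $\cD_\lambda$ does not vanish on a non-zero smooth function of the form $\Pi e_i\in L^2_\lambda$.
\end{proof}

\end{document}
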